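\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title{Ramsey numbers of hypergraphs with small bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\nib}[1]{\noindent {\bf #1}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\epsilon}
\newcommand{\gap}{\mathrm{gap}}
\def\qed{\hfill $\Box$ \medskip}

\begin{document}
\maketitle

\begin{abstract}
We determine asymptotically the Ramsey number of every tightly connected
$k$-partite $k$-graph with bounded degree and sublinear bandwidth, by a formula
that extends Burr's formula for trees. We also show that the $k$-uniform tight
cycle on $N$ vertices has Ramsey number $(1+1/\gcd(k,N)+o(1))N$, which proves a
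conjecture of Haxell, {\L}uczak, Peng, R\"odl, Ruci\'nski and Skokan.
\end{abstract}

\section{Introduction}

The Ramsey number $r(H)$ of a $k$-graph $H$ is the least $n$ such that every
red/blue colouring of the $k$-subsets of an $n$-set contains a monochromatic copy
of $H$. An early success of the regularity method was the theorem of Chv\'atal,
R\"odl, Szemer\'edi and Trotter \cite{CRST} that graphs of bounded degree have
linear Ramsey numbers. The constant of proportionality can be exponential in the
degree, even for bipartite graphs \cite{GRR}, but much more is known for graphs
that are easy to cut into pieces. Burr \cite{B} observed that a tree with parts of
sizes $N_1 \le N_2$ has Ramsey number at least $\max\{2N_1+N_2,2N_2\}-1$, and
Haxell, {\L}uczak and Tingley \cite{HLT} proved that this is asymptotically
correct for trees of small maximum degree. The graph blow-up lemma has since led to
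good bounds for general graphs of small bandwidth, see \cite{ABS,MSST}.

Hypergraphs of bounded degree also have linear Ramsey numbers
\cite{CFS,CFKO,NORS}, but the correct constant has been found only for special
families. Loose cycles were treated in \cite{H1,GSS}. The central example is the
{\em tight cycle} $C^k_N$, whose edges are all sets of $k$ consecutive elements
of $\mb{Z}_N$. Haxell, {\L}uczak, Peng, R\"odl, Ruci\'nski and Skokan \cite{H2}
found its Ramsey number asymptotically for $k=3$, and conjectured a formula for all
$k$. When $k$ divides $N$ the conjecture was proved by Lo and Pfenninger \cite{LP}
for $k=4$, and by Pfenninger \cite{P} for all $k$. As far as we know, the case in
which $k$ does not divide $N$ has remained open for every $k \ge 4$. Keevash's
hypergraph blow-up lemma \cite{K} is strong enough to embed far more general
hypergraphs than cycles without wasting space. What has been missing is a
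description of the coloured structures into which they should be embedded.

In this paper we give such a description, and obtain the correct constant for a
large class of hypergraphs. The terms in the following statement are defined at
the end of this introduction.

\begin{theo}\label{partite}
For any $k \ge 3$, $D \ge 1$ and $\eps>0$ there is $\beta>0$ such that the
following holds for large $N$. Suppose $H$ is a tightly connected $k$-partite
$k$-graph on $N$ vertices, with parts of sizes $N_1 \le \cdots \le N_k$, maximum
degree at most $D$ and bandwidth at most $\beta N$. Then
\[ r(H) = N + \max_{1 \le i \le k} \Big( N_i - \sum_{j<i} N_j \Big) \pm \eps N. \]
The upper bound holds even if $H$ is not tightly connected.
\end{theo}

Setting $k=2$ in the formula gives back that of Burr. The theorem covers all
tight trees of bounded degree, and shows that $r(H) \le (2+\eps)N$ however large
the fixed values of $k$ and $D$ may be. Our second theorem is the conjecture from
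\cite{H2}.

\begin{theo}\label{cycle}
For fixed $k \ge 3$ we have $r(C^k_N) = \big(1+\frac{1}{\gcd(k,N)}+o(1)\big)N$.
\end{theo}

We follow {\L}uczak's method of connected matchings \cite{L}, so the main task is
to find a suitable monochromatic tight component. The components of a colouring are
arranged in a tree; a closely related fact, derived from the Hex theorem, is a key
step in \cite{P}. Our main new observation is that a component which separates this
tree must be of one of two kinds. Either one can reorder the vertices of an edge
arbitrarily by walking in the component, or the component consists of all $k$-sets
that meet some fixed set in a fixed number of vertices. With this in hand we show
that each unsuitable component points towards a better part of the tree, and that
no two neighbours can point at each other.

The paper is arranged as follows. Section 2 gives the lower bound, and reduces both
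theorems to a single upper bound. Section 3 is about the structure of
monochromatic components, and is elementary. In section 4 we combine its
conclusion with the blow-up lemma to prove the upper bound. Section 5 has
applications to trees, triangulations and other kinds of cycles, and we end with
some open problems.

\medskip

\nib{Notation.}\
We write $[n]=\{1,\cdots,n\}$, and $e-x+v$ for $(e \sm \{x\}) \cup \{v\}$.
A {\em $k$-graph} is a family of $k$-sets, called edges, on a given vertex set.
The {\em degree} of a vertex is the number of edges containing it.
A $k$-graph is {\em $k$-partite} if its vertices are divided into $k$ parts so that
every edge meets every part. Its {\em bandwidth} is the least $b$ for which the
vertices can be numbered $1,\cdots,N$ so that any two in a common edge differ by at
most $b$. Two $k$-sets are {\em adjacent} if they share exactly $k-1$ vertices, and
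a family of $k$-sets is {\em connected} if it is connected under adjacency.
A $k$-graph is {\em tightly connected} if its edge set is connected and it has no
isolated vertices. All colourings use the two colours red and blue.
Hierarchies of constants are read from right to left: $\alpha \ll \beta$ means that
$\alpha$ is positive and sufficiently small in terms of $\beta$.

\section{The lower bound and the main theorem}

Given non-negative numbers $x_1,\cdots,x_d$, list all of their subset sums in
increasing order, and let $\gap(x_1,\cdots,x_d)$ be the largest difference between
consecutive terms. If $x_1 \le \cdots \le x_d$ then
\begin{equation}\label{eq:gap}
\gap(x_1,\cdots,x_d) = \max_i \Big( x_i - \sum_{j<i} x_j \Big).
\end{equation}
Indeed, no subset sum lies strictly between $\sum_{j<i} x_j$ and a larger $x_i$,
which gives one inequality. The other follows by induction on $d$, as the subset
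sums are those of $x_1,\cdots,x_{d-1}$ together with their translates by $x_d$.

Call a set $J \sub V(H)$ {\em balanced} if $|e \cap J|$ is the same for all edges
$e$ of $H$. The following parity colouring is the one used for cycles in \cite{H2}.

\begin{lemma}\label{lower} {\bf (Lower bound)}
Suppose $H$ is a tightly connected $k$-graph on $N$ vertices, $0 \le x<x' \le N$
are integers, and no balanced set has size strictly between $x$ and $x'$.
Then $r(H) \ge N+x'-x-1$.
\end{lemma}

\nib{Proof.}
Take disjoint sets $A$ and $B$ of sizes $x'-1$ and $N-x-1$, and colour each
$k$-subset $e$ of $A \cup B$ by the parity of $|e \cap A|$. Adjacent sets of the
same colour meet $A$ in the same number of vertices. So in any monochromatic copy of
$H$ the vertices in $A$ form a balanced set $J$. But $|J| \le x'-1$ and
$N-|J| \le N-x-1$, which is a contradiction. \qed

Our main theorem is a matching upper bound for hypergraphs that can be wrapped
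thinly around a tight cycle.

\begin{theo}\label{main} {\bf (Upper bound)}
Suppose $k \ge 3$ and $1/N \ll \beta \ll \eps, 1/D, 1/k$. Let $H$ be a $k$-graph
on $N$ vertices with maximum degree at most $D$. Suppose that $V(H)$ is partitioned
into sets $W_1,\cdots,W_L$, each of size at most $\beta N$ and possibly empty, such
that every edge has one vertex in each of $W_{p+1},\cdots,W_{p+k}$ for some $p$
(with subscripts modulo $L$). Let $d=\gcd(k,L)$, and for $i \in [d]$ let $N_i$ be
the sum of $|W_p|$ over all $p \equiv i$ mod $d$. Then
\[ r(H) \le N + \gap(N_1,\cdots,N_d) + \eps N. \]
\end{theo}

We show now that this implies the two theorems in the introduction.

\medskip

\nib{Proof of Theorem \ref{cycle}.}
Let $d=\gcd(k,N)$. Theorem \ref{main} with $L=N$ and $W_p=\{p\}$ gives the upper
bound, as $\gap(N/d,\cdots,N/d)=N/d$. A subset of $\mb{Z}_N$ is balanced exactly
when it is invariant under adding $k$, so its size is a multiple of $N/d$.
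Lemma \ref{lower} gives the lower bound. \qed

\nib{Proof of Theorem \ref{partite}.}
Two adjacent edges differ in a pair of vertices from the same part, and a balanced
set contains both of these vertices or neither. So if $H$ is tightly connected then
every balanced set is a union of parts. The lower bound follows from
Lemma \ref{lower} and (\ref{eq:gap}).

For the upper bound, number the vertices so as to witness bandwidth at most
$b=\lfloor \beta N \rfloor$. Put a vertex $x$ of the $i$th part into $W_p$, where
$p$ is the largest integer with $p \equiv i$ mod $k$ and $p \le k+x/b$.
Then $|W_p| \le kb$ for all $p$. For the vertices $x$ of any one edge,
$\lfloor x/b \rfloor$ takes values in $\{h,h+1\}$ for some $h$. The subscripts used
by this edge are then $h+2,\cdots,h+k$ and one of $h+1$, $h+k+1$, so they are
consecutive. Now apply Theorem \ref{main}, with $k\beta$ in place of $\beta$, taking
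$L$ to be a large multiple of $k$. \qed

\section{Monochromatic components}

This section has four subsections. The first two describe how the components of a
colouring fit together. In the third we use this description to find a component
with enough room for the embedding. The fourth extends the result to colourings in
which a few $k$-sets are missing, as happens after applying a regularity lemma.

Until the fourth subsection, $V$ is a set of $n$ vertices, where $n$ is large, and
all $k$-subsets of $V$ are coloured. A {\em component} is a maximal connected family
of $k$-sets of one colour. The {\em density} of a family is the proportion of all
$k$-sets that belong to it.

\subsection{The component tree}

Let $\mc{T}$ be the graph whose vertices are the components, in which $M$ and $M'$
are joined if some set in $M$ is adjacent to some set in $M'$. It is connected, and
joined components have different colours.

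\begin{lemma}\label{tree} {\bf (Component tree)}
$\mc{T}$ is a tree.
\end{lemma}

\nib{Proof.}
We first show that the steps of any closed walk of adjacent $k$-sets, counted
modulo $2$, form a sum of triangles. Identify $V$ with $[n]$ and give each $k$-set
$e$ the weight $\sum_{v \in e} 2^v$. Consider an occurrence of the heaviest set $e$
on the walk. Its two neighbours on the walk are $e-x+u$ and $e-y+v$, where $u<x$
and $v<y$. If $x=y$ or $u=v$ then these neighbours are equal or adjacent, and we
shorten the walk by omitting $e$. Otherwise, at least one of $e-x+v$ and $e-y+u$ is
lighter than $e$. It is adjacent to $e$ and to both neighbours, and we use it in
place of $e$. In either case we change the walk by a sum of triangles and remove an
occurrence of its heaviest set, so by repeating this we reach a trivial walk.

Now fix an edge $MM'$ of $\mc{T}$. Two sets of any triangle have the same colour, so
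lie in the same component. Therefore every triangle, and hence every closed walk,
has an even number of steps between $M$ and $M'$. As components are connected, a
cycle of $\mc{T}$ through $MM'$ would give a closed walk with exactly one such step.
Thus $\mc{T}$ has no cycle. \qed

A {\em branch} of a component $M$ is a maximal connected family of $k$-sets outside
$M$. Each branch is the union of the components in one of the trees of $\mc{T}-M$,
so the branches of $M$ correspond to its neighbours in $\mc{T}$.

\subsection{Flexible components and walls}

To wrap a cycle of given length around a component, we need to keep track of the
order of the vertices in an edge. This point of view has also been used for the
Tur\'an problem for tight cycles, see Sankar \cite{S}.

\begin{defn}\label{def-ordered}
Join two $k$-tuples of distinct vertices if they differ in exactly one coordinate
and their underlying sets have the same colour. An {\em ordered component} is a
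connected component of the resulting graph. A component $M$ is {\em flexible} if
all orderings of all its sets lie in one ordered component.
\end{defn}

An ordered component contains an ordering of every set in the corresponding
component. Any permutation of the coordinates maps ordered components to ordered
components, so it fixes an ordered component $\mc{K}$ as soon as it maps one tuple
of $\mc{K}$ into $\mc{K}$.

Given $e \in M$, we say that $p,q \in e$ are {\em exchangeable} if interchanging
them in an ordering of $e$ does not change the ordered component. This does not
depend on the ordering, and is an equivalence relation on $e$. Since transpositions
generate the symmetric group, $M$ is flexible if all vertices of some $e \in M$ are
exchangeable. We will repeatedly use the following fact:
\begin{equation}\label{eq:swap}
\mbox{if $e$, $e-p+v$ and $e-q+v$ belong to $M$ then $p$ and $q$ are exchangeable in $e$.}
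\end{equation}
To see this, replace $p$ by $v$, then $q$ by $p$, then $v$ by $q$. In particular,
a component that contains all $k$-subsets of some $(k+1)$-set is flexible.

For $J \sub V$, {\em level $j$ of $J$} is the family of $k$-sets $e$ with
$|e \cap J|=j$. Every level is connected. We call a component a {\em wall} if it is
equal to level $j$ of $J$ for some $J \sub V$ and $0<j<k$. The next lemma is the key
to the paper.

\begin{lemma}\label{wall} {\bf (Separating components)}
A component with at least two branches is either flexible or a wall.
\end{lemma}

\nib{Proof.}
Suppose $M$ has at least two branches and is not flexible. Let $\mc{A}$ be one
branch, let $\mc{Z}$ consist of the $k$-sets outside $\mc{A}$ that have a neighbour
in $\mc{A}$, and let $\mc{B}$ consist of all remaining $k$-sets. Then
$\mc{Z} \sub M$, and no set in $\mc{A}$ is adjacent to a set in $\mc{B}$.
Call $e \in \mc{Z}$ {\em critical} if it has neighbours in both $\mc{A}$ and
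$\mc{B}$. There is a critical set, since $\mc{B}$ contains a second branch and the
family of all $k$-sets is connected.

Fix a critical set $e$. For any $v \notin e$, the $k$-subsets of $e \cup \{v\}$ are
pairwise adjacent, so they do not include members of both $\mc{A}$ and $\mc{B}$.
They are not all in $\mc{Z}$, as $M$ is not flexible. We call $v$ {\em high} if one
of them is in $\mc{A}$, and {\em low} if one of them is in $\mc{B}$. Thus each
$v \notin e$ is of exactly one kind, and both kinds occur. For high $v$ and low $v'$
we define non-empty sets
\[ P_v = \{p \in e: e-p+v \in \mc{A}\}, \qquad
   Q_{v'} = \{p \in e: e-p+v' \in \mc{B}\}. \]
They are disjoint, because $e-p+v$ is adjacent to $e-p+v'$. For $p \in e \sm P_v$ we
have $e-p+v \in \mc{Z}$, so by (\ref{eq:swap}) all vertices of $e \sm P_v$ are
exchangeable. The same is true of $e \sm Q_{v'}$. These two sets cover $e$, and $M$
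is not flexible, so they are disjoint. Therefore $P_v$ and $Q_{v'}$ partition $e$.
As this holds for all $v$ and $v'$, the sets $P=P_v$ and $Q=Q_{v'}$ depend only on
$e$.

Let $J(e)$ consist of $Q$ and all high vertices, and let $j=|Q|$, so that $0<j<k$.
We have shown that a neighbour of $e$ belongs to $\mc{A}$, $\mc{Z}$ or $\mc{B}$
according as it lies in level $j+1$, $j$ or $j-1$ of $J(e)$.

\medskip

\nib{Claim.} Any neighbour $f$ of $e$ in level $j$ of $J(e)$ is critical, and
$J(f)=J(e)$.

\nib{Proof.} Suppose $f=e-q+v$, where $q \in Q$ and $v$ is high. (The other case,
in which a low vertex replaces a vertex of $P$, follows by interchanging the roles
of $\mc{A}$ and $\mc{B}$.) We know that $f \in \mc{Z}$. For $p \in P$ and low $v'$
we have
\[ f-p+q = e-p+v \in \mc{A}, \qquad f-v+v' = e-q+v' \in \mc{B}. \]
So $f$ is critical. With respect to $f$, the vertex $q$ is high, $P \sub P(f)$,
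$v \in Q(f)$, and every low vertex remains low. For $q' \in Q \sm \{q\}$ we have
$f-q'+q=e-q'+v \in \mc{Z}$, so $q' \in Q(f)$. For any high $v'' \ne v$ we have
$f-v+v''=e-q+v'' \in \mc{Z}$, so $v''$ remains high. This proves the claim.

\medskip

Write $J=J(e)$. Since level $j$ of $J$ is connected, the Claim shows that all its
members $f$ are critical with $J(f)=J$. In particular this level is contained in
$M$, and its neighbours in level $j+1$ are in $\mc{A}$, so not in $M$. Suppose that
a neighbour $f-q+v'$ in level $j-1$ belongs to $M$. For $p \in P(f)$ we also have
$f-p+v' \in M$, so $p$ and $q$ are exchangeable by (\ref{eq:swap}). Then all
vertices of $f$ are exchangeable, which is a contradiction. Hence $M$ is exactly
level $j$ of $J$. \qed

\subsection{Finding a good component}

For the rest of this section we fix a divisor $d$ of $k$, and weights
$a_1,\cdots,a_k \ge \eta$ with sum $1$, where $\eta>0$. Later $a_i$ will be roughly
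the proportion of $H$ that must be embedded using the $i$th coordinate. None of the
constants in this section depends on $d$ or on the choice of weights.

We say that $I \sub [k]$ is {\em periodic} if it is a union of residue classes
modulo $d$, and write $a(I)=\sum_{i \in I} a_i$. Let $g$ be the largest difference
between consecutive values of $a(I)$ for periodic $I$, so that $\eta \le g \le 1$.
For every $\lambda \in [0,1]$ there is a periodic $I$ with
\begin{equation}\label{eq:round}
a(I) \le (1+g)\lambda \quad \mbox{ and } \quad 1-a(I) \le (1+g)(1-\lambda).
\end{equation}
Indeed, if we maximise $a(I)$ subject to the first inequality, then $a(I)=1$ or
$a(I)+g>(1+g)\lambda$, and either alternative gives the second.

\begin{defn}\label{def-packing}
An ordered component $\mc{K}$ is {\em periodic} if it is fixed by shifting the
coordinates cyclically through $d$ places. A {\em packing} of $\mc{K}$ is a function
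$y:\mc{K} \to [0,\infty)$ such that
\[ \sum_{i=1}^k \ \sum_{x \in \mc{K}:\, x_i=v} a_i\, y(x) \le 1
\quad \mbox{ for every } v \in V. \]
We write $\nu(\mc{K})$ for the maximum of $\sum_x y(x)$ over all packings.
A {\em cover} of $\mc{K}$ is a function $w:V \to [0,1/\eta]$ such that
$\sum_i a_i w(x_i) \ge 1$ for every $x \in \mc{K}$.
\end{defn}

By linear programming duality, $\nu(\mc{K})$ is the minimum of
$w(V)=\sum_{v \in V} w(v)$ over all covers. (The restriction $w \le 1/\eta$ costs
nothing, as $a_i \ge \eta$.) We say that $w:V \to [0,1/\eta]$ is {\em small} if
$w(V)<(1-\eta)n/(1+g)$. A $k$-set is {\em $w$-light} if it has an ordering $x$ with
$\sum_i a_i w(x_i)<1$.

\begin{lemma}\label{light} {\bf (Light sets)}
Suppose $1/n \ll \eta,1/k$, and that $w$ and $w'$ are small. Then
\begin{itemize}
\item[(i)] the family of $w$-light sets is connected, and contains all $k$-subsets
of some set of at least $\eta n$ vertices,
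\item[(ii)] some $k$-set is both $w$-light and $w'$-light.
\end{itemize}
\end{lemma}

\nib{Proof.}
(i) Fix a set $e_0$ of $k$ vertices with the lowest values of $w$. A light set stays
light when a vertex outside $e_0$ is replaced by a vertex of $e_0$, so it is
connected to $e_0$ through light sets. Also, at least $\eta n$ vertices have
$w(v)<1$, and any $k$ of them form a light set.

(ii) Let $z(v) \in \mb{R}^2$ be obtained from $(w(v),w'(v))$ by rounding each
coordinate up to a multiple of $\eta/8$. Call a value of $z$ {\em popular} if it is
taken by at least $k$ vertices. The number of other vertices is bounded in terms of
$\eta$ and $k$. So the average of $z$ over the vertices with popular values has both
coordinates less than $(1-\eta)/(1+g)+\eta/4 < 1/(1+g)$. Move this average in the
direction $(-1,-1)$ as far as possible within the convex hull of the popular values.
We obtain popular values $z_1$, $z_2$ (possibly equal) and $\lambda \in [0,1]$ such
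that both coordinates of $\lambda z_1+(1-\lambda)z_2$ are less than $1/(1+g)$.
Choose $I$ by (\ref{eq:round}), and distinct vertices $x_1,\cdots,x_k$ with
$z(x_i)=z_1$ for $i \in I$ and $z(x_i)=z_2$ for $i \notin I$. Then both coordinates
of $\sum_i a_i z(x_i) = a(I)z_1+(1-a(I))z_2$ are less than $1$. \qed

Now we come to the main result of the section.

\begin{theo}\label{good} {\bf (Good component)}
Suppose $1/n \ll \rho \ll \eta,1/k$. In any colouring of the $k$-subsets of an
$n$-set there is a periodic ordered component $\mc{K}$ with
$|\mc{K}| \ge \rho\binom{n}{k}$ and $\nu(\mc{K}) \ge (1-\eta)n/(1+g)$.
\end{theo}

\nib{Proof.}
Suppose that there is no such $\mc{K}$. We will assign to every component $M$ one of
its branches $B(M)$. There are four types of component, where each component is
given the first type that applies to it.

\begin{description}

\item[Type 1: $M$ has density less than $\rho$.]
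In a random sequence of $2k$ distinct vertices, the $k+1$ sets of $k$ consecutive
terms form a path, and each is uniformly distributed. So with probability at least
$1-(k+1)\rho$ the first and last sets lie in the same branch of $M$. These two sets
are distributed as two independent $k$-sets conditioned to be disjoint. It follows
that the squares of the densities of the branches have sum at least $1-(k+2)\rho$.
We let $B(M)$ be a branch of density at least $1-(k+2)\rho$.

\item[Type 2: $M$ is flexible.]
The ordered component over $M$ is periodic and has size at least
$\rho\binom{n}{k}$, so by assumption it has a small cover $w$. No set in $M$ is
$w$-light. By Lemma \ref{light}(i) all $w$-light sets lie in one branch, which we
take as $B(M)$.

\item[Type 3: $M$ is a wall.]
Say $M$ is level $j$ of $J$. Every set in $M$ meets both $J$ and $V \sm J$, so each
of these has size at least $\rho n/k$. Choose $I$ by (\ref{eq:round}) with
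$\lambda=|J|/n$. We make this choice once for each partition of $V$ into two sets,
using the complement of $I$ for the complement of $J$. Thus level $|I|$ of $J$,
which we call the {\em target}, depends only on the partition $\{J,V \sm J\}$.

Suppose that $|I|=j$. The tuples $x$ with $\{i: x_i \in J\}=I$ then lie in a single
ordered component over $M$, which is periodic because $I$ is periodic. By
(\ref{eq:round}), spreading a total weight of $n/(1+g)$ equally over these tuples
gives a packing, contrary to our assumption. So $|I| \ne j$, and we let $B(M)$ be
the branch containing the target.

If $|I|<j$ then $B(M)$ contains all levels below $j$, and so all $k$-subsets of
$V \sm J$. In this case $\eta \le 1-a(I) \le 2|V \sm J|/n$. Similarly, if $|I|>j$
then $B(M)$ contains all $k$-subsets of $J$, and $|J| \ge \eta n/2$.

\item[Type 4: all other components.]
Such a component $M$ is not flexible, so it omits at least one $k$-subset of every
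$(k+1)$-set. By Lemma \ref{wall} it has exactly one branch $B(M)$. This is the
complement of $M$, and has density at least $1/(k+1)$.

\end{description}

Note that for types 2 and 3 the branch $B(M)$ contains all $k$-subsets of a set of
at least $\eta n/2$ vertices. Therefore every $B(M)$, of any type, has density
greater than $(k+2)\rho$.

Each component $M$ points to its neighbour in $\mc{T}$ that lies in $B(M)$. A tree
has fewer edges than vertices, so by Lemma \ref{tree} there are neighbours $M$ and
$M'$ that point to each other. Then $B(M)$ and $B(M')$ are the two sides of the edge
$MM'$, so they are disjoint. We show that this is impossible.

Neither component has type 1, as otherwise the densities of $B(M)$ and $B(M')$ would
sum to more than $1$. Suppose next that $M$ has type 4. Then $M$ is a leaf of
$\mc{T}$, so $B(M')=M$. If $M'$ has type 2 or 3 then $M$ contains all $k$-subsets of
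a $(k+1)$-set, so is flexible, which is false. If $M'$ has type 4 then $M$ and $M'$
are the only components. By Ramsey's theorem one of them contains all $k$-subsets of
a $(k+1)$-set, which gives the same contradiction. So both components have type 2
or 3, and by Lemma \ref{light}(ii) they do not both have type 2.

Thus we may assume that $M$ has type 3, say that it is level $j$ of $J$, with $I$
and $\lambda$ as above. Suppose $M'$ has type 2, with small cover $w$. There are $k$
vertices of $J$ with $w(v) \le w(J)/(|J|-k)$, and similarly for $V \sm J$. Form a
tuple $x$ from such vertices, with $x_i \in J$ exactly when $i \in I$. As
$|J|,|V \sm J| \ge \rho n/k$, by (\ref{eq:round}) we have
\[ \sum_i a_i w(x_i) \le (1+\eta)\left( \frac{a(I)w(J)}{\lambda n}
+ \frac{(1-a(I))w(V \sm J)}{(1-\lambda)n} \right)
\le (1+\eta)(1+g)\frac{w(V)}{n} < 1. \]
So the target of $M$ contains a $w$-light set, which lies in $B(M) \cap B(M')$.

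Finally, suppose $M'$ has type 3, say that it is level $j'$ of $J'$. By symmetry we
can assume that $M'$ meets level $j-1$ of $J$. Every set in that level is adjacent to
$M$, so has the opposite colour to $M$. Hence the whole level is contained in $M'$,
and $|e \cap J'|=j'$ for all its members $e$. By exchanging vertices of $V \sm J$ we
see that $J'$ either contains $V \sm J$ or is disjoint from it. As $0<j'<k$, this
forces $j-1>0$, and then the same argument applies to $J$. Therefore $J'$ is $J$ or
$V \sm J$. Now $M$ and $M'$ have the same target, which lies in $B(M) \cap B(M')$.
This contradiction completes the proof. \qed

\subsection{Almost complete colourings}

The definitions of ordered components, packings and covers also make sense when
some $k$-sets are uncoloured: we simply ignore their orderings. The lower bound on
$|\mc{K}|$ in Theorem \ref{good} allows us to pass to this setting by sampling.

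\begin{lemma}\label{almost}
Suppose $1/t,\xi \ll \eta,1/k$, and that all but at most $\xi\binom{t}{k}$ of the
$k$-subsets of $[t]$ are coloured. Then there is a periodic ordered component
$\mc{K}$ with $\nu(\mc{K}) \ge (1-2\eta)t/(1+g)$.
\end{lemma}

\nib{Proof.}
Introduce constants with $1/t,\xi \ll 1/s \ll \rho \ll \eta,1/k$, and write
$\rho'=\rho/(2k!)$. Call an ordered component {\em large} if it has at least
$\rho' t^k/4$ tuples. There are at most $4/\rho'$ large ordered components, and for
each of them we fix a cover $w_{\mc{K}}$ of total weight $\nu(\mc{K})$. Collect the
other ordered components into at most $4/\rho'+1$ groups, each having at most
$\rho' t^k/2$ tuples in total.

Choose $S \sub [t]$ of size $s$ uniformly at random. With positive probability,
\begin{itemize}
\item[(i)] all $k$-subsets of $S$ are coloured,
\item[(ii)] each group has fewer than $\rho' s^k$ tuples inside $S$, and
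\item[(iii)] $w_{\mc{K}}(S)/s \le \nu(\mc{K})/t+\eta/2$ for every large $\mc{K}$.
\end{itemize}
Indeed, (i) fails with probability at most $\xi s^k$. Properties (ii) and (iii)
follow from Chebyshev's inequality: the count in (ii) has mean at most
$\rho' s^k/2$ and variance $O_k(s^{2k-1})$, and $w_{\mc{K}}(S)$ has variance at most
$s/\eta^2$.

Fix such an $S$, and let $\mc{K}'$ be given by Theorem \ref{good} for the colouring
of $S$. It is contained in an ordered component $\mc{K}$ of the whole colouring.
This is periodic, since it contains a tuple together with its shift. It is large by
(ii), since $|\mc{K}'| \ge \rho\binom{s}{k} \ge \rho' s^k$. The restriction of
$w_{\mc{K}}$ to $S$ is a cover of $\mc{K}'$, so by (iii)
\[ \frac{\nu(\mc{K})}{t} \ge \frac{\nu(\mc{K}')}{s}-\frac{\eta}{2}
\ge \frac{1-2\eta}{1+g}. \]
This proves the lemma. \qed

\section{The embedding}

In this section we prove Theorem \ref{main}. We start by stating the results that we
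need from hypergraph regularity theory.

\subsection{Regular approximation and the blow-up lemma}

Suppose $V_1,\cdots,V_r$ are disjoint sets. A set is {\em partite} if it meets each
$V_i$ at most once, and its {\em index} is the set of $i$ for which it meets $V_i$.
A {\em complex} $G$ is a family of partite sets that is closed under taking subsets.
We write $G_I$ for its members of index $I$, and $G^*_I$ for the partite sets of
index $I$ all of whose proper subsets are in $G$. The {\em relative density} at $I$
is $d_I(G)=|G_I|/|G^*_I|$. For $|I| \ge 2$, we say that $G_I$ is
{\em $\delta$-regular} if for every subcomplex $F$ with $|F^*_I|>\delta|G^*_I|$ the
proportion of $F^*_I$ that lies in $G_I$ is $d_I(G) \pm \delta$.

If $R$ is a simplicial complex on $[r]$, we say that $G$ is {\em $R$-indexed} if it
contains all single vertices and the indices of its members are exactly the sets in
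$R$. It is {\em $\delta$-regular} if $G_I$ is $\delta$-regular for every $I \in R$
with $|I| \ge 2$.

The first tool is the Regular Approximation Lemma of R\"odl and Schacht
\cite[Theorem 14]{RS}, which we use in the following form.

\begin{theo}\label{ral} {\bf (Regular approximation)}
For any $k$, $t_0$, $\mu>0$ and function $f:\mb{N} \to (0,1)$ there is $A_0$ such
that the following holds for all large $n$ divisible by $A_0!$. Suppose $G^0$ is a
$k$-graph on $n$ vertices. Then there are integers $t_0 \le t \le A \le A_0$, a
partition of the vertices into $t$ clusters of equal size, a $k$-graph $G^1$ with
$|G^0 \triangle G^1| \le \mu n^k$, and a partition into cells of the partite sets of
each index of size less than $k$, with the following properties.
\begin{itemize}
\item[(i)] The cells of single vertices are the clusters. If two sets lie in the
same cell then so do their subsets of any given index.
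\item[(ii)] For every partite $k$-set $S$, of index $X$ say, the union $P$ of the
cells containing proper subsets of $S$ is an $f(A)$-regular complex with all
relative densities at least $1/A$. It remains $f(A)$-regular if we add
$G^1 \cap P^*_X$ as its part of index $X$.
\end{itemize}
\end{theo}

The second tool is Keevash's blow-up lemma. The statement below is
\cite[Theorem 6.32]{K} with no restricted positions, applied after adding isolated
vertices to $H$.

\begin{theo}\label{blowup} {\bf (Blow-up lemma)}
Suppose $1/n \ll 1/r,\delta$ and $\delta \ll d_0 \ll \theta \ll 1/C,1/D,1/k$.
Let $R$ be a simplicial complex on $[r]$, with sets of size at most $k$, in which
each point lies in at most $D$ sets. Let $G$ be a $\delta$-regular $R$-indexed
complex on $V_1,\cdots,V_r$, where $n \le |V_i| \le Cn$ for all $i$. Suppose that
$d_I(G) \ge d_0$ for all $I \in R$, and that whenever $|I|=k$ we have
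$d_I(G) \ge 1/3$ and at most $\theta|G_I|$ members of $G_I$ are marked.

Let $H$ be a $k$-graph of maximum degree at most $D$ on disjoint sets
$X_1,\cdots,X_r$ with $|X_i| \le (1-2\theta^{1/3})|V_i|$, in which every edge is
partite and has index in $R$. Then there is a copy of $H$ whose edges are unmarked
members of $G$.
\end{theo}

We also use two standard facts, which follow from the counting and restriction
lemmas \cite[Theorem 6.14 and Lemma 6.18]{K}. Suppose
$\delta_0 \ll \delta,d_0,\kappa,1/k$, and $G$ is a $\delta_0$-regular complex on
$V_1,\cdots,V_k$, indexed by all subsets of $[k]$, with relative densities at least
$d_0$. Then $|G_{[k]}| \ge \frac{1}{2}d_0^{2^k}\prod_i |V_i|$. Furthermore, if we
replace each $V_i$ by any subset of size at least $\kappa|V_i|$, then the resulting
complex is $\delta$-regular and each relative density changes by at most $\delta$.

\subsection{Proof of the upper bound}

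We may assume that $\eps<1$. Choose constants with
\[ 1/t_0,\mu \ll \xi,\theta \ll \eta \ll \eps,1/D,1/k. \]
For each integer $A$ we choose further constants, depending on $A$, with
\[ f(A) \ll \delta \ll d_0,\zeta \ll 1/Z \ll 1/A,\theta. \]
Let $A_0$ be given by Theorem \ref{ral}. Finally, suppose that $\beta$ is
sufficiently small compared with $\zeta$ for every $A \le A_0$, and that $N$ is
sufficiently large.

Let $H$ be as in Theorem \ref{main}, and write $\gamma=\gap(N_1,\cdots,N_d)/N$.
Consider any colouring on $\lfloor (1+\gamma+\eps)N \rfloor$ vertices. By discarding
fewer than $A_0!$ vertices we can assume that their number $n$ is divisible by
$A_0!$, where $(1+\gamma+0.9\eps)N \le n \le 3N$. Apply Theorem \ref{ral} to the
$k$-graph $G^0$ of red sets. This fixes $t$ and $A$, and so also $Z$, $\zeta$, $d_0$
and $\delta$. We find a monochromatic copy of $H$ in four steps.

\medskip

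\nib{Step 1.} We colour almost all $k$-sets of clusters. As in the method of regular
slices \cite{ABCM}, we keep just one cell for each index. To select these, choose one
vertex uniformly at random from each cluster, independently, and keep the cells that
contain sets of chosen vertices. The kept cells form a complex $P$.

For a $k$-set $X \sub [t]$, let $\mu_X$ be the proportion of $P^*_X$ that lies in
$G^0 \triangle G^1$. The possible sets $P^*_X$ partition the $k$-sets of index $X$,
and each occurs with probability proportional to its size. So $\mb{E}\mu_X$ is the
proportion of all $k$-sets of index $X$ that lie in $G^0 \triangle G^1$. We can
therefore fix $P$ so that the average of $\mu_X$ over all $X$ is at most $2k!\mu$.

We leave $X$ uncoloured if $\mu_X>\theta/4$, which happens for at most
$\xi\binom{t}{k}$ sets $X$. Otherwise, if at least half of $P^*_X$ lies in $G^1$ we
colour $X$ red and let $G_X=P^*_X \cap G^1$. If not, we colour $X$ blue and let
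$G_X=P^*_X \sm G^1$. In both cases $G_X$ is $f(A)$-regular over $P$, with relative
density at least $1/2$. Mark the members of $G_X$ that lie in $G^0 \triangle G^1$.
At most $\theta|G_X|/2$ sets are marked, and every unmarked member of $G_X$ has the
same colour as $X$ in the original colouring.

\medskip

\nib{Step 2.} We cut $H$ into pieces. Let $m=\lfloor \zeta N \rfloor$. As
$k\beta N \le m/2$, we can greedily divide $[L]$ into intervals, called {\em blocks},
such that every block except the last has length divisible by $k$, and the sum of
$|W_p|$ over any block is between $m$ and $3m$. Every block has length at least $k$,
and the number $q$ of blocks satisfies $N/(3m) \le q \le N/m$.

A {\em bin} is a pair $(b,i) \in [q] \times [k]$. It contains those $p$ in block $b$
with $p \equiv i$ mod $k$. Let $X_{b,i}$ be the union of the corresponding sets
$W_p$. We give this bin the {\em size}
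\[ s_{b,i} = |X_{b,i}|+\lceil 6\eta m \rceil. \]
The bins of any one block have total size at most $4m$, and the total size $S$ of all
bins satisfies $N \le S \le (1+7k\eta)N$. Define $a_i=S^{-1}\sum_b s_{b,i}$. Then
$\sum_i a_i=1$ and $a_i \ge 2\eta N/S \ge \eta$. For every periodic $I$, the sum
$a(I)$ is within $7k\eta$ of the corresponding subset sum of $N_1/N,\cdots,N_d/N$.
So the number $g$ defined in section 3 satisfies $g \le \gamma+14k\eta$.

By Lemma \ref{almost}, the colouring of Step 1 has a periodic ordered component
$\mc{K}$ with a packing $y$ of total weight $Y \ge (1-2\eta)t/(1+g)$. Without loss of
generality $\mc{K}$ is red.

\medskip

\nib{Step 3.} We assign bins to clusters. We will choose tuples
$x(1),\cdots,x(q) \in \mc{K}$, and assign the bin $(b,i)$ to the cluster $x(b)_i$, so
that
\begin{itemize}
\item[(i)] $x(b)$ and $x(b+1)$ differ in at most one coordinate, for $1 \le b<q$,
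\item[(ii)] $x(q)_{i+L}=x(1)_i$ for all $i$, with subscripts modulo $k$, and
\item[(iii)] the bins assigned to any cluster have total size at most $n/t$.
\end{itemize}

Divide the blocks into $Z$ runs of consecutive blocks, as equally as possible. Each
run has at least $3t^k$ blocks, and its bins have total size at most $8N/Z$. For each
run independently, choose a tuple $x \in \mc{K}$ with probability $y(x)/Y$, and use
it for all blocks of the run. As $y$ is a packing, the expected total size assigned
to a cluster $v$ is
\[ \sum_{i=1}^k S a_i \sum_{x \in \mc{K}:\, x_i=v} \frac{y(x)}{Y} \le \frac{S}{Y}
\le \Big(1+\gamma+\frac{\eps}{2}\Big)\frac{N}{t}. \]
The variance is at most $(8N/Z)S \le 16N^2/Z$. Since $1/Z \ll 1/t,\eps$, by
Chebyshev's inequality there is an outcome in which no cluster exceeds its
expectation by more than $\eps N/(8t)$.

Now we modify this assignment to obtain (i) and (ii). Keep $x(1)$, and let $x'$ be
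the tuple with $x'_{i+L}=x(1)_i$ for all $i$. Then $x' \in \mc{K}$, because $\mc{K}$
is periodic and $d$ divides $L$. Any two tuples of $\mc{K}$ are joined by a path in
$\mc{K}$ with fewer than $t^k$ steps. In each run after the first, we reassign the
first $t^k$ blocks so that they follow such a path from the tuple of the previous
run to the tuple of the current run, repeating tuples as necessary. In the same way
we reassign the last $t^k$ blocks of the last run so that they end with $x(q)=x'$.
The reassigned bins have total size at most $4Zt^k m \le \eps N/(8t)$. Every cluster
now receives at most $(1+\gamma+3\eps/4)N/t \le n/t$, so (iii) holds.

\medskip

\nib{Step 4.} We apply the blow-up lemma. A {\em window} is the set of $k$ bins
containing $p+1,\cdots,p+k$ (modulo $L$), for some $p$. Every edge of $H$ has one
vertex in each set $X_{b,i}$ of some window. We claim that the clusters assigned to
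any window form a red $k$-set. This is clear for a window inside one block. A window
that meets blocks $b$ and $b+1$ receives the first few coordinates of $x(b+1)$ and
the remaining coordinates of $x(b)$. By (i), these form one of the tuples $x(b)$ and
$x(b+1)$. A window that meets the last block and the first block comes from the
positions $L-k+c+1,\cdots,L$ and $1,\cdots,c$, for some $c$. By (ii), position
$L-k+i$ has cluster $x(1)_i$, so this window receives exactly the clusters of $x(1)$.
This proves the claim.

Let $R$ be the simplicial complex on the set of bins that consists of all subsets of
windows. Each bin lies in fewer than $2k$ windows, so in fewer than $k2^{k+1}$ sets
of $R$. By (iii), we can choose disjoint sets $V_{b,i}$ of size $s_{b,i}$, each inside
the cluster assigned to its bin, and we do so uniformly at random. Define an
$R$-indexed complex $G$ on these sets as follows. For $I \in R$, let $X$ be the set
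of clusters assigned to $I$. We obtain $G_I$ by restricting to the chosen sets the
cell $P_X$ if $|I|<k$, or the family $G_X$ if $|I|=k$.

Each $V_{b,i}$ contains at least an $\eta\zeta$-proportion of its cluster. So $G$ is
$\delta$-regular, with all relative densities at least $d_0$, and those of windows at
least $1/3$. For any window $I$, the expected size of $G_I$ and the expected number
of its marked members are the same multiple of the corresponding numbers for $G_X$.
Both quantities have variance $O(n^{2k-1})$, and $\mb{E}|G_I|=\Omega(n^k)$, where the
implied constants do not depend on $N$. The number of windows is also bounded
independently of $N$. Thus we can fix the sets $V_{b,i}$ so that at most
$\theta|G_I|$ members of $G_I$ are marked, for every window $I$.

Finally, we have $6\eta m \le |V_{b,i}| \le 4m$ and
$|X_{b,i}| \le |V_{b,i}|-6\eta m \le (1-2\theta^{1/3})|V_{b,i}|$. Therefore
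Theorem \ref{blowup} applies, with $C=1/\eta$ and with $\max\{D,k2^{k+1}\}$ in place
of $D$. It gives a copy of $H$ whose edges are unmarked members of red families
$G_X$. This is a red copy of $H$ in the original colouring, which proves
Theorem \ref{main}. \qed

\section{Applications}

In this section we give some examples to which Theorem \ref{partite} applies.

\subsection{Trees and triangulations}

A {\em tight tree} is a $k$-graph that can be built from a single edge by repeatedly
adding an edge consisting of a new vertex and $k-1$ vertices of an existing edge. It
is tightly connected and $k$-partite, and the graph of pairs covered by its edges has
treewidth $k-1$. A triangulation of the sphere in which all vertex degrees are even
is $3$-colourable, so its faces form a tightly connected $3$-partite $3$-graph.
B\"ottcher, Pruessmann, Taraz and W\"urfl \cite{BPTW} showed that $N$-vertex graphs
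of bounded degree have bandwidth $o(N)$ if they are planar or have bounded treewidth.
We deduce the following hypergraph version of Burr's formula.

\begin{coro}\label{trees}
Fix $k \ge 3$ and $D$. Suppose $H$ has $N$ vertices and maximum degree at most $D$,
and is either a $k$-uniform tight tree or, for $k=3$, a triangulation of the sphere
with even degrees. If its parts have sizes $N_1 \le \cdots \le N_k$ then
$r(H)=N+\max_i \big(N_i-\sum_{j<i} N_j\big)+o(N)$.
\end{coro}

\subsection{Cycles with smaller overlaps}

The upper bound in Theorem \ref{partite} can be sharp even when $H$ is not tightly
connected. Suppose $1 \le \ell<k$, and that $s=k-\ell$ divides $N$. The
{\em $\ell$-cycle} on $\mb{Z}_N$ has edges $\{is+1,\cdots,is+k\}$ for $0 \le i<N/s$.
The case $\ell=1$ of the next result is the theorem on loose cycles from
\cite{H1,GSS}.

\begin{coro}\label{ell}
Fix $1 \le \ell<k$ such that $s=k-\ell$ does not divide $k$, and let
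$u=1/(s\lceil k/s \rceil)$. The $k$-uniform $\ell$-cycle on $N$ vertices has Ramsey
number $(1+u+o(1))N$.
\end{coro}

\nib{Proof.}
Write $k=qs+h$ with $0<h<s$, so that $u=1/((q+1)s)$. Every vertex lies in at most
$q+1$ edges, so any set meeting all edges has size at least $uN$. For the lower
bound, take disjoint sets $A$ and $B$ of sizes $\lceil uN \rceil-1$ and $N-1$, colour
the $k$-sets that meet $A$ red, and colour the others blue.

For the upper bound we construct a partition into $k$ parts, by giving labels from
$[k]$ to the vertices $1,\cdots,N+k$ in order. The first edge gets all $k$ labels.
When we move from one edge to the next, $s$ labels are released, and we may give them
to the $s$ new vertices in any order. Except during the last $T$ moves, where $T$
depends only on $k$, we give each label to the new vertex that is congruent modulo
$s$ to its previous holder. Then each label recurs with period $(q+1)s$ or $qs$, and
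both periods occur.

We use the last $T$ moves to make the labels of $N+1,\cdots,N+k$ agree with those of
$1,\cdots,k$. To see that this is possible, index the places in the current edge by
residues modulo $k$. Each move allows an arbitrary permutation of the labels in some
interval $\{is+1,\cdots,is+s\}$ of places. These intervals recur periodically.
Since $0<h<s$, every two consecutive places lie together in one of them. So for large
enough $T$ we can achieve any permutation.

The parts of the resulting partition satisfy $N_1=uN+O(1)$ and $N_i \le 2uN+O(1)$ for
all $i$. Hence $\max_i (N_i-\sum_{j<i} N_j) \le uN+O(1)$. The cycle has bounded degree
and bandwidth, so the result follows from Theorem \ref{partite}. \qed

\subsection{Concluding remarks}

Our results are asymptotic, and it would be interesting to know the order of the
error terms. For tight cycles Lemma \ref{lower} gives
$r(C^k_N) \ge N+N/\gcd(k,N)-1$, and one may ask whether this is correct up to an
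additive constant. A stability version of Theorem \ref{good} would be a natural first
step.

Corollary \ref{ell} and Theorem \ref{cycle} do not cover $\ell$-cycles for which
$k-\ell$ is a divisor of $k$ greater than $1$. When $k$ divides $N$ such a cycle is
contained in $C^k_N$, and the colouring in the proof of Corollary \ref{ell} shows that
its Ramsey number is $(1+1/k+o(1))N$. For other lengths one should exploit the fact
that these cycles can step over a wall.

Finally, Lemma \ref{wall} does not use the number of colours, but Lemma \ref{tree}
relies on two sets of any triangle having the same colour. An extension of our
results to three or more colours would need a replacement for the component tree.

\end{document}
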